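\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Widim}{\mathrm{Widim}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Amenable coverings, energy and mean dimension]{Holomorphic maps from amenable coverings, energy and mean dimension}
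\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tsukamoto bounded the mean dimension of the space of Brody curves in an $n$-dimensional projective algebraic set by $4n$ times the mean energy. We prove this inequality with the coefficient $2(n+1)$, and with the complex plane replaced by any amenable covering of a projective manifold, of any dimension, which has no compact subvariety of positive dimension through a general point. The coefficient is optimal for every such covering of dimension at most $n$. For coverings of larger dimension the mean dimension vanishes. The main step is a Clifford--Severi inequality for $L^2$ sections of random line bundles.
\end{abstract}

\maketitle

\section{Main results}

\subsection{Moduli spaces of holomorphic maps}
Gromov \cite{Gromov} proposed to measure spaces of holomorphic maps from a non-compact manifold with a cocompact amenable group action by their mean dimension. When the source is the complex plane, Tsukamoto \cite{T1} showed that the mean dimension is controlled by the mean energy. We find the sharp form of this relation for curved sources of arbitrary dimension.

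Let $V$ be a connected complex manifold of dimension $m\geq 1$. Let $\Gamma$ be a countable amenable group acting on $V$ holomorphically, freely and properly discontinuously. \textit{We assume the following throughout the paper.}
\begin{quote}
(V) The quotient $V/\Gamma$ is a projective manifold, and almost every point of $V$ lies on no compact irreducible analytic subset of positive dimension.
\end{quote}
The second condition says that the covering is generically large (cf.\ Koll\'ar \cite{Kollar}). It forces $\Gamma$ to be infinite.

\begin{example}
Condition (V) holds for $V=\C^m$ with $\Gamma=\mathbb{Z}[\sqrt{-1}]^m$. More generally it holds for every amenable Galois covering of a projective manifold which is Stein.
\end{example}

\begin{example}
Take a projective manifold whose Albanese map is generically finite onto its image. Then (V) holds for its maximal abelian covering, and for every amenable Galois covering lying above this one. These coverings can have exponential volume growth and can contain compact curves.
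\end{example}

The target $X$ will be either a compact complex manifold with a Hermitian form $\omega$, or an algebraic set in $\C P^N$, possibly singular or reducible. In the second case $\omega$ is the Fubini--Study form, scaled so that lines have area one. The group $\Gamma$ acts on holomorphic maps $f:V\to X$ by $f\mapsto f\circ\gamma$. An \textit{invariant family} is a non-empty $\Gamma$-invariant set $\M$ of such maps which is compact in the compact-open topology. We denote its mean dimension by $\dim(\M:\Gamma)$. The main example is
\[ \M_c(V,X):=\{f:V\to X \text{ holomorphic}\mid f^*\omega\leq c^2\omega_0\}\qquad (c>0), \]
where $\omega_0$ is any $\Gamma$-invariant Hermitian form on $V$. For the Euclidean plane, $\M_1(\C,X)$ is the space of Brody curves.

\subsection{Mean dimension and mean energy}
Fix a relatively compact Borel fundamental domain $D\subset V$ with non-empty interior. Fix also a F{\o}lner sequence, i.e.\ finite sets $Q_i\subset\Gamma$ with $|Q_i\gamma\setminus Q_i|=o(|Q_i|)$ for each $\gamma\in\Gamma$. The \textit{mean energy} of an invariant family $\M$, and that of an invariant probability measure $\mu$ on $\M$, are
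\[ e(\M):=\lim_{i\to\infty}\frac{1}{|Q_i|}\sup_{f\in\M}\int_{Q_iD}\frac{(f^*\omega)^m}{m!},\qquad
e(\mu):=\int_\M\int_D\frac{(f^*\omega)^m}{m!}\,d\mu(f). \]
Each term of the sequence is at least $e(\mu)$. Averaging maximizers over $Q_i$ shows that the limit exists and equals $\max_\mu e(\mu)$.

For $V=\C$ and $\Gamma=\mathbb{Z}[\sqrt{-1}]$, the ergodic theorem identifies $e(\M_1(\C,X))$ with the mean energy $e(X)$ of \cite{T1}. The main theorem of \cite{T1} is
\begin{equation}\label{eq:old}
\dim(\M_1(\C,X):\Gamma)\leq 4n\,e(X),\qquad n=\dim_\C X .
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X\subset\C P^N$ be an algebraic set of dimension $n$. Every invariant family $\M$ of holomorphic maps $V\to X$ satisfies
\[ \dim(\M:\Gamma)\leq 2(n+1)\,e(\M). \]
\end{theorem}

The coefficient does not depend on $V$, $\Gamma$ or $m$, and there is no lower order term. In particular:

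\begin{corollary}
For every $c>0$ we have
\[ \dim(\M_c(V,X):\Gamma)\leq 2(n+1)\,c^{2m}\int_{V/\Gamma}\frac{\omega_0^m}{m!}. \]
If $n<m$, then $\dim(\M_c(V,X):\Gamma)=0$.
\end{corollary}

\begin{remark}
The case $V=\C$ has been studied in depth since \eqref{eq:old}. Matsuo--Tsukamoto \cite{MT} and Tsukamoto \cite{T2} proved that the space of Brody curves in $\C P^N$ has mean dimension $2(N+1)e(\C P^N)$. Tsukamoto \cite{T3} proved the corresponding upper bound for each invariant measure. Recently Liu--Wang--Wu \cite[Corollary 7.4]{LWW} obtained $\dim(\M:\C)\leq 2n\,e(\M)$ for every irreducible non-linear $X$, together with finer bounds in terms of rational curves. So we claim nothing new for $V=\C$. For general sources, the estimates in the literature that we know of are those of Gromov \cite[Section 0.6 and Chapter 3]{Gromov}. They are stated in terms of the Lipschitz constant, and their constants are not sharp.
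\end{remark}

\begin{remark}
The second condition in (V) cannot be dropped. Regard the Brody curves in $\C P^1$ as maps from $\C\times\C P^1$. They form a family of positive mean dimension, and $(f^*\omega)^2=0$ for all of them.
\end{remark}

\subsection{The case of $\C P^N$}
Theorem \ref{thm:main} is optimal for each individual source.

\begin{theorem}\label{thm:optimal}
Let $N\geq m$. Then
\[ \sup_\M\frac{\dim(\M:\Gamma)}{e(\M)}=2(N+1), \]
where $\M$ runs over the invariant families of maps $V\to\C P^N$ with $e(\M)>0$.
\end{theorem}

We can also identify the mean dimension itself. For $f:V\to\C P^N$ let $\cL_f$ be the Hilbert space of $L^2$ holomorphic sections of $f^*\cO(1)$, with respect to an invariant volume form on $V$. Let $\{s_j\}$ be an orthonormal basis of $\cL_f$, and set
\[ \dim_\mu\cL:=\int_\M\int_D\sum_j|s_j|^2\,d\vol\,d\mu(f),\qquad h^0(\M):=\sup_\mu\dim_\mu\cL . \]

\begin{theorem}\label{thm:formula}
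Let $m\geq2$ and $\M_c=\M_c(V,\C P^N)$. For $0<c<c'$ we have
\[ \dim(\M_c:\Gamma)\leq 2(N+1)\,h^0(\M_c)\leq\dim(\M_{c'}:\Gamma). \]
Hence $\dim(\M_c:\Gamma)=2(N+1)h^0(\M_c)$ for all but countably many $c$.
\end{theorem}

The next theorem connects $h^0$ with the energy. It is the heart of the paper.

\begin{theorem}\label{thm:CS}
For every invariant probability measure $\mu$ on an invariant family of maps $V\to\C P^N$,
\[ \dim_\mu\cL\leq e(\mu). \]
\end{theorem}

The point is the factor $1/m!$ in $e(\mu)$. The Riemann--Roch formula does not give this inequality, because it involves the Chern classes of $V$ and the higher cohomology. The analogous inequality on a compact source is false: $\cO(1)$ has $m+1$ independent sections on $\C P^m$. The closest earlier results are the Clifford--Severi inequalities of Barja \cite{Barja} and Zhang \cite{Zhang}. They concern a single line bundle on a variety of maximal Albanese dimension, and their proofs use the multiplication maps of an abelian variety. Such maps are not available under (V).

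\subsection{Smooth targets}
Among smooth connected targets, only linear subspaces need the coefficient $2(n+1)$.

\begin{theorem}\label{thm:smooth}
Let $X\subset\C P^N$ be a smooth connected variety of dimension $n$ which is not a linear subspace. Every invariant family $\M$ of maps $V\to X$ satisfies
\[ \dim(\M:\Gamma)\leq 2n\,e(\M). \]
\end{theorem}

For $n>m$ this is optimal by Theorem \ref{thm:optimal}, since the Segre variety $\C P^{n-1}\times\C P^1$ contains a linear $\C P^{n-1}$. If we give up the value of the constant, then the target need not be projective or even K\"ahler.

\begin{theorem}\label{thm:Hermitian}
For each compact Hermitian manifold $X$ there is a constant $C(X)$, independent of $V$ and $\Gamma$, such that every invariant family $\M$ of maps $V\to X$ satisfies
\[ \dim(\M:\Gamma)\leq C(X)\,e(\M). \]
In particular $\dim(\M:\Gamma)=0$ if $\dim_\C X<m$.
\end{theorem}

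\begin{problem}
Does Theorem \ref{thm:smooth} hold for singular irreducible $X$? It does when $V=\C$, by \cite{LWW}. For general $V$ and singular $X$ we prove only Theorem \ref{thm:main}.
\end{problem}

\subsection{Organization of the paper}
Section 2 collects the facts on mean dimension and von Neumann dimension that we need. Section 3 bounds the mean dimension by the von Neumann dimension of the infinitesimal deformations. Theorem \ref{thm:CS} is proved in Section 4, which is independent of Section 3. Section 5 proves Theorems \ref{thm:main}, \ref{thm:smooth} and \ref{thm:Hermitian}. Section 6 proves Theorems \ref{thm:optimal} and \ref{thm:formula}.

\section{Mean dimension and von Neumann dimension}

\subsection{Conventions}
We set $dd^c=\frac{\sqrt{-1}}{\pi}\partial\bar\partial$. Let $A$ be the pull-back to $V$ of a positive Hermitian line bundle on $V/\Gamma$, and let $\omega_V$ be its first Chern form. Distances and integrals on $V$ refer to the complete K\"ahler metric $\omega_V$. After replacing $A$ by a power, its $L^2$ holomorphic sections have no common zero. This follows from the $L^2$ estimates for $\bar\partial$ \cite[Chapter VIII]{Demailly}.

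An invariant family is uniformly equicontinuous on $V$. Hence, for a Hermitian holomorphic vector bundle $E$ on the target, the Cauchy estimates and the mean value inequality hold for sections of $f^*E$ on balls of a fixed small radius. The constants do not depend on $f$ or on the ball. In particular $L^2$ holomorphic sections are bounded and tend to zero at infinity.

For a Hilbert space $\cH$ of $L^2$ holomorphic sections with orthonormal basis $\{s_j\}$, the \textit{Bergman function} is
\begin{equation}\label{eq:Bergman}
B_\cH(z):=\sum_j|s_j(z)|^2=\sum_i\sup_{s\in\cH,\ \|s\|\leq1}|\langle s(z),e_i\rangle|^2 ,
\end{equation}
where $\{e_i\}$ is an orthonormal basis of the fiber at $z$. For sections over $V$ it is uniformly bounded.

\subsection{Review of mean dimension}
We refer to \cite{Gromov,LW}. An $\varepsilon$-embedding is a continuous map whose fibers have diameter at most $\varepsilon$. For a compact metric space, $\Widim_\varepsilon$ is the least dimension of a finite polyhedron into which it has an $\varepsilon$-embedding. A closed Euclidean ball of dimension $d$ and radius greater than $\varepsilon$ has $\Widim_\varepsilon=d$ \cite[p.~333]{Gromov}.

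For a finite set $Q\subset\Gamma$ let $d_Q(f,g)$ be the supremum over $QD$ of the distance between $f$ and $g$. By unique continuation and compactness, this metric defines the topology of $\M$. Then
\[ \dim(\M:\Gamma)=\lim_{\varepsilon\to0}\lim_{i\to\infty}\frac{\Widim_\varepsilon(\M,d_{Q_i})}{|Q_i|}. \]

\subsection{Von Neumann dimension}
The following formalism goes back to Atiyah \cite{Atiyah} and Connes \cite{Connes}. Let $\mu$ be an invariant probability measure on $\M$. We regard $f$ as a random map with law $\mu$, and write $\E$ for the expectation. An object on $V$ depending measurably on $f$ is \textit{equivariant} if the object attached to $f\circ\gamma$ is the pull-back by $\gamma$ of the one attached to $f$. In Section 4 the objects also depend on independent random labels on $\Gamma$; nothing below is affected by this.

A \textit{module} is an equivariant closed subspace $\cH$ of the space of $L^2$ sections of an equivariant Hermitian bundle. The base of the bundle is $V$, or an equivariant locally finite subset of $V$ with the counting measure. Let $P$ be the orthogonal projection onto $\cH$ and $1_\Omega$ the multiplication by the indicator function of $\Omega$. Set
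\[ \dim_\mu\cH:=\E\tr(1_DP1_D). \]
For a module of holomorphic sections this equals $\E\int_DB_\cH$, which is finite. The dimension is additive over countable orthogonal sums, and it vanishes only if $\cH=0$ almost surely. If $\dim_\C\cH\leq1$ almost surely, then $|Q|\dim_\mu\cH\leq1$ for all finite $Q\subset\Gamma$, and so $\cH=0$.

\begin{lemma}\label{lem:rank}
(1) If $T:\cH\to\cH'$ is an equivariant bounded operator between modules, then $\dim_\mu\cH\leq\dim_\mu\ker T+\dim_\mu\cH'$.

(2) Let $\cH$ be a module of holomorphic sections. Suppose we are given, equivariantly, a locally finite set $\Pi\subset V$ and one linear condition on the $k$-jet at each point of $\Pi$. Let $\cH'\subset\cH$ be the submodule defined by these conditions. Then $\dim_\mu\cH\leq\dim_\mu\cH'+\E\,|\Pi\cap D|$.
\end{lemma}

\begin{proof}
(1) Let $U$ be the partial isometry in the polar decomposition of $T$. The invariance of $\mu$ gives, with Hilbert--Schmidt norms,
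\[ \dim_\mu(\cH\ominus\ker T)=\sum_\gamma\E\|1_{\gamma D}U1_D\|_{HS}^2=\sum_\gamma\E\|1_DU1_{\gamma^{-1}D}\|_{HS}^2=\dim_\mu\overline{T\cH}. \]
(2) Normalize the functionals at the points of $\Pi\cap\gamma D$ to have norm at most $|\Pi\cap\gamma D|^{-1}$ on $k$-jets. They then define a bounded operator $\cH\to\ell^2(\Pi)$. Now apply (1).
\end{proof}

\begin{lemma}\label{lem:Stokes}
Let $T$ be an equivariant real $(m-1,m-1)$-current of order zero whose mass on $D$ has finite expectation. If $dd^cT\geq-C\omega_V^m$ for a constant $C$, then $\E\int_Ddd^cT=0$.
\end{lemma}

\begin{proof}
Take a compactly supported smooth $\phi\geq0$ with $\sum_\gamma\phi\circ\gamma=1$. By invariance,
\[ \E\int_Ddd^cT=\E\int_V\phi\,dd^cT=\E\int_Vdd^c\phi\wedge T=\E\int_D\sum_\gamma dd^c(\phi\circ\gamma)\wedge T=0.\qedhere \]
\end{proof}

\begin{lemma}\label{lem:Liouville}
Let $\cH$ be a module of holomorphic sections, and $T$ an equivariant linear map from $\cH$ to the holomorphic functions on $V$. Suppose that $|Ts|\leq W|s|$ wherever $W$ is finite, for an equivariant function $W:V\to[0,\infty]$ with $\E\int_D\log(1+W)<\infty$. Then $T=0$ almost surely.
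\end{lemma}

\begin{proof}
Let $\{s_j\}$ be an orthonormal basis and $u:=\log(1+\sum_j|Ts_j|^2)$. We have $u\leq\log(1+W^2B_\cH)$. The partial sums give plurisubharmonic functions which are bounded in $L^1_{loc}$, and hence locally uniformly bounded. So $(Ts_j)_j$ is a holomorphic map into $\ell^2$, and $u$ is smooth and plurisubharmonic. It is independent of the basis, hence equivariant.

Lemma \ref{lem:Stokes} applied to $u\,\omega_V^{m-1}$ gives $dd^cu=0$. Thus every $Ts_j$, and so every $Ts$, is constant. The module $\cH\ominus\ker T$ therefore has complex dimension at most one, and so it is zero.
\end{proof}

\section{Discretization and infinitesimal deformations}

Let $Y$ be a compact Hermitian manifold, $X\subset Y$ a closed analytic set, and $\M$ an invariant family of maps $V\to X$. Consider the finite chain $X\supset\mathrm{Sing}\,X\supset\mathrm{Sing}(\mathrm{Sing}\,X)\supset\cdots$. For $f\in\M$ let $X_f$ be its smallest member containing $f(V)$. Then $f(z)$ is a smooth point of $X_f$ for all $z$ outside a proper analytic subset of $V$. We call a holomorphic section $v$ of $f^*TY$ \textit{tangent} if $v(z)\in T_{f(z)}X_f$ at all these $z$. Let $\cT$ be the module of $L^2$ tangent sections over $V$.

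\begin{theorem}\label{thm:linear}
$\dim(\M:\Gamma)\leq2\sup_\mu\dim_\mu\cT$, where $\mu$ runs over the invariant probability measures on $\M$.
\end{theorem}

We embed $Y$ smoothly in some $\R^q$, so that differences of maps make sense.

\begin{lemma}\label{lem:sample}
There is a finite set $S\subset D$ such that $\sup_V|f-g|\leq2\sup_{\Gamma S}|f-g|$ for all $f,g\in\M$.
\end{lemma}

\begin{proof}
There is a constant $C$ with $\sup_V|d(f-g)|\leq C\sup_V|f-g|$. When $\sup_V|f-g|$ is small, this follows from the Cauchy estimates in charts. Otherwise it follows from the uniform bound on $df$ and $dg$. Choose $S$ so that every point of $V$ is within $1/(2C)$ of $\Gamma S$.
\end{proof}

Set $b:=q|S|$ and $\Phi^Q(f):=f|_{QS}\in\R^{b|Q|}$. Let $\cP_j^Q$ be the partition of $\M$ according to the dyadic cube of side $2^{-j}$ which contains $\Phi^Q(f)$. In this section logarithms and the entropy $H$ are taken to base $2$. We use Shearer's inequality: if the sets $R_1,\dots,R_s$ cover each point of $R$ at least $k$ times, then $kH(\cP_j^R)\leq\sum_iH(\cP_j^{R_i})$. The same holds for conditional entropy.

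The next lemma is a version, for amenable groups, of the variational inequality of Lindenstrauss--Tsukamoto \cite{LT}. The use of randomly shifted grids also appears in \cite[Section 2]{LWW}, as does, for $V=\C$, the passage from entropy growth to limits of normalized differences.

\begin{lemma}\label{lem:measure}
Let $0<a<\dim(\M:\Gamma)$. After a translation of $Y$ in $\R^q$, there are an invariant probability measure $\mu$ and a constant $C$ such that $H_\mu(\cP_j^Q)\geq(aj-C)|Q|$ for all finite $Q$ and all large $j$.
\end{lemma}

\begin{proof}
Choose $\varepsilon$ with $\lim_i\Widim_\varepsilon(\M,d_{Q_i})/|Q_i|>a$. By Lemma \ref{lem:sample} and compactness there are $\tau>0$ and a finite set $K\subset\Gamma$ containing $1$ such that $|\Phi^K(f)-\Phi^K(g)|_\infty\leq\tau$ implies $d_{\{1\}}(f,g)\leq\varepsilon$. The sets $R=Q_iK$ form a F{\o}lner sequence, and $\Widim_\varepsilon(\M,d_{Q_i})\geq a|R|$ for large $i$.

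Fix such an $i$. We claim that for each $t\in[0,\tau)^{b|R|}$ there is $f_t\in\M$ such that
\[ \Phi^R(f_t)_l\in t_l+\tau\mathbb{Z}\quad\text{for at least $a|R|$ indices $l$}. \]
Suppose not. By compactness there is $0<\delta<\tau/2$ such that, for every $f$, fewer than $a|R|$ coordinates $\Phi^R(f)_l$ are within $\delta$ of $t_l+\tau\mathbb{Z}$. Apply to the $l$-th coordinate the continuous function which equals $p$ on $[t_l+p\tau+\delta,\,t_l+(p+1)\tau-\delta]$ for each $p\in\mathbb{Z}$ and is affine in between. This gives an $\varepsilon$-embedding of $(\M,d_{Q_i})$ into a cubical complex of dimension less than $a|R|$, a contradiction.

The condition on $(t,f_t)$ is closed, so we can choose $f_t$ measurably. Let $\nu_R$ be the law of $f_t$ for uniformly distributed $t$. Summing over the possible sets of indices, we see that every cube of side $2^{-j}\leq\tau$ parallel to the axes contains $\Phi^R(f_t)$ with probability at most $2^{b|R|}(2^{-j}/\tau)^{a|R|}$. Hence $H_{\nu_R}(\cP_j^R)\geq(aj-C)|R|$, wherever the dyadic grid is placed.

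Let $\mu_R$ be the average over $\gamma\in R$ of the images of $\nu_R$ under $f\mapsto f\circ\gamma$. Let $\mu$ be a limit of a subsequence of the $\mu_R$. It is invariant. Translate $Y$ so that the coordinates of $\Phi^{\{1\}}$ are $\mu$-almost surely not dyadic rationals. The sets $\gamma Q$ with $\gamma\in RQ^{-1}$ cover each point of $R$ exactly $|Q|$ times. By Shearer's inequality and the concavity of entropy,
\[ |Q|\,H_{\nu_R}(\cP_j^R)\leq\sum_{\gamma\in RQ^{-1}}H_{\nu_R}(\cP_j^{\gamma Q})\leq|R|\,H_{\mu_R}(\cP_j^Q)+o(|R|). \]
Divide by $|R|$ and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Take $a$ and $\mu$ as in Lemma \ref{lem:measure}. We show $a\leq2\dim_\mu\cT$. Refine all the partitions by the value of $X_f$, which is $\Gamma$-invariant. The entropy rates $h_j:=\lim_iH_\mu(\cP_j^{Q_i})/|Q_i|$ satisfy $h_j\geq aj-C$ for large $j$. Hence for every integer $k\geq1$,
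\begin{equation}\label{eq:increment}
ak\leq\limsup_{j\to\infty}\,(h_{j+k}-h_j).
\end{equation}
For finite sets $Q,Q',R\subset\Gamma$, Shearer's inequality gives
\[ H_\mu(\cP_{j+k}^R)\leq H_\mu(\cP_j^{RQ^{-1}Q'})+\frac{|RQ^{-1}|}{|Q|}H_\mu(\cP_{j+k}^Q\mid\cP_j^{Q'}). \]
Let $R$ run through the F{\o}lner sequence, and then let $Q'$ increase to $\Gamma$. We obtain
\begin{equation}\label{eq:conditional}
h_{j+k}-h_j\leq\frac{1}{|Q|}H_\mu(\cP_{j+k}^Q\mid\cP_j^\Gamma)\leq\frac{1}{|Q|}\,\E\log N_j(f).
\end{equation}
Here $N_j(f)\leq2^{kb|Q|}$ is the number of atoms of $\cP_{j+k}^Q$ of positive conditional probability at $f$. Almost surely each of these meets the atom $\cP_j^\Gamma(f)$ containing $f$.

If $g\in\cP_j^\Gamma(f)$, then $X_g=X_f$, and $2^j|g-f|\leq2\sqrt q$ on all of $V$ by Lemma \ref{lem:sample}. By Montel's theorem in charts, any sequence $2^j(g_j-f)$ with $g_j\in\cP_j^\Gamma(f)$ and $j\to\infty$ has a subsequence converging locally uniformly to a tangent section $v$ with $|v|\leq2\sqrt q$. So for large $j$, depending on $f$, $Q$ and $k$, every point of
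\[ Z_j:=\{2^j(\Phi^Q(g)-\Phi^Q(f))\mid g\in\cP_j^\Gamma(f)\}\subset[-1,1]^{b|Q|} \]
is within Euclidean distance $2^{-k}$ of $v|_{QS}$ for some such $v$.

Fix $r\geq1$ and $0<\eta<1$. Let $B_r(z)$ be the value at $z$ of the Bergman function of the $L^2$ tangent sections on the open ball of radius $r$ around $z$. Let $\Omega:=QD$, and let $\Omega'$ be its open $r$-neighborhood. On the Hilbert space of $L^2$ tangent sections over $\Omega'$ define an operator $0\leq T\leq1$ by $\langle Tv,v\rangle=\int_\Omega|v|^2$. By \eqref{eq:Bergman} we have $\tr T\leq\int_\Omega B_r$. Let $W$ be the span of the eigenvectors with eigenvalue at least $1-\eta$. Then
\[ \dim_\C W\leq\frac{1}{1-\eta}\int_\Omega B_r,\qquad \mathrm{dist}(v,W)^2\leq\frac1\eta\int_{\Omega'\setminus\Omega}|v|^2 . \]
For the bounded sections $v$ above, the last integral is $o(|Q|)$ along the F{\o}lner sequence, uniformly in $f$ and $v$. By the mean value inequality we can therefore fix $Q$, independent of $f$, such that $v|_{QS}$ is within $2^{-k}\sqrt{|Q|}$ of the linear space $W|_{QS}$.

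Set $M:=b|Q|$, and let $d\leq\min(M,2\dim_\C W)$ be the real dimension of $W|_{QS}$. The ball of radius $\sqrt M$ in this space is covered by $(3\cdot2^k)^d$ balls of radius $2^{-k}\sqrt M$. For large $j$ the concentric balls in $\R^M$ of radius $3\cdot2^{-k}\sqrt M$ cover $Z_j$. By comparing volumes, each of them meets at most $(4\sqrt{2\pi e})^M$ cubes of a grid of side $2^{-k}$. Therefore, with an absolute constant $C$,
\[ \limsup_{j\to\infty}\log N_j(f)\leq\frac{2k}{1-\eta}\int_\Omega B_r+Cb|Q|. \]
Now \eqref{eq:increment}, \eqref{eq:conditional} and Fatou's lemma for bounded functions give
\[ ak\leq\frac{2k}{1-\eta}\,\E\int_DB_r+Cb . \]
Divide by $k$. Let $k\to\infty$, $\eta\to0$ and $r\to\infty$. By \eqref{eq:Bergman} and Montel's theorem, the bounded functions $B_r$ decrease to $B_\cT$. Hence $a\leq2\dim_\mu\cT$.
\end{proof}

\section{$L^2$ sections and mean energy}

In this section we prove Theorem \ref{thm:CS}. We count sections by their leading monomials at a sparse random set of points, in the spirit of Okounkov bodies \cite{LM}. A rescaling turns the convex hull of the exponents into Monge--Amp\`ere mass (cf.\ Witt Nystr\"om \cite{WN}).

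A set of lattice points can have many more elements than the volume of its convex hull. This is no longer so once a unit cube is added to the hull. The next lemma shows that under (V) the cube can be added at an arbitrarily small cost. It is an analogue of the growth of Seshadri constants in towers of finite coverings \cite{DD}.

Fix a point $x\in D$ which lies on no compact irreducible analytic subset of positive dimension.

\begin{lemma}\label{lem:pole}
Let $\varepsilon>0$. There are a coordinate ball $U=\{|z|<1\}$ centered at $x$, whose translates are disjoint, and a continuous function $\psi:V\to[-\infty,\infty)$ with compact support, such that
\[ \varepsilon\omega_V+dd^c\psi\geq0,\qquad\psi>0\text{ on }\partial U,\qquad\psi\leq(2m+1)\log|z|+O(1)\text{ on }U. \]
\end{lemma}

\begin{proof}
Let $\cH$ be the space of $L^2$ holomorphic sections of $A$. Its Bergman function is continuous, positive and $\Gamma$-invariant. Hence it is bounded below by a positive constant. Let $\cH'\subset\cH$ consist of the sections vanishing at $x$ to order at least $(2m+1)/\varepsilon$. This subspace has finite codimension, so $B_\cH-B_{\cH'}$ tends to zero at infinity. Thus the common zero set of $\cH'$ is a \textit{compact} analytic set. By the choice of $x$, the point $x$ is isolated in it.

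Take a small coordinate ball $U$ whose boundary avoids this set, and scale the coordinates so that its radius is one. Choose finitely many $s_i\in\cH'$ with $\sum|s_i|^2>1$ on $\partial U$. The function $\psi_0:=\frac\varepsilon2\log\sum|s_i|^2$ satisfies $\varepsilon\omega_V+dd^c\psi_0\geq0$ and tends to $-\infty$ at infinity. Set $\psi:=\psi_0$ on $U$ and $\psi:=\max(\psi_0,0)$ outside $U$.
\end{proof}

We use the Bedford--Taylor product $(dd^cu)^m$ of continuous plurisubharmonic functions, its continuity under locally uniform convergence, and the Chern--Levine--Nirenberg inequality \cite[Chapter III]{Demailly}. We also use the following standard formula. If $P(\zeta)=\sum_\alpha c_\alpha|\zeta^\alpha|^2$ is a finite sum with all $c_\alpha>0$, and $P(0)>0$, then
\begin{equation}\label{eq:toric}
\int_{\C^m}\bigl(dd^c\tfrac12\log P\bigr)^m=m!\,\vol(\text{convex hull of the exponents }\alpha).
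\end{equation}
It follows by changing variables with the gradient of $\frac12\log P$, regarded as a convex function of $(\log|\zeta_1|,\dots,\log|\zeta_m|)$.

\begin{proof}[Proof of Theorem \ref{thm:CS}]
Fix $\varepsilon>0$ and take $U$ and $\psi$ from Lemma \ref{lem:pole}. Let $K$ be a compact neighborhood of $\overline U\cup\operatorname{supp}\psi$. Give the elements of $\Gamma$ independent uniform labels in $[0,1]$, independent of $f$. Let $\Pi$ be the set of points $\gamma x$ such that $\gamma$ has a smaller label than every $\gamma'\neq\gamma$ with $\gamma'K\cap\gamma K\neq\emptyset$. Then $\Pi$ is equivariant and almost surely non-empty, and the sets $\gamma K$ with $\gamma x\in\Pi$ are disjoint. We transport the coordinates $z$ to each $\gamma U$.

\textit{Step 1: leading monomials.}
Fix $w_1,\dots,w_m\in[1,2]$ linearly independent over $\mathbb{Q}$. Give $\beta\in\mathbb{Z}_{\geq0}^m$ the weight $w\cdot\beta$. The weights are distinct and tend to infinity, so they arrange the multi-indices in a sequence. Let $\beta^+$ be the successor of $\beta$.

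Let $\cL_\beta\subset\cL$ be the module of sections whose Taylor series at \textit{every} point of $\Pi$ contains only monomials of weight at least $w\cdot\beta$. For $s\in\cL_\beta$ and $y\in\Pi$, the coefficient $\lambda_{y,\beta}(s)$ of $z^\beta$ at $y$ is an element of the fiber of $f^*\cO(1)$, independent of the local frame. Set
\[ I(y):=\{\beta\mid\lambda_{y,\beta}\text{ is not identically zero on }\cL_\beta\}\qquad(y\in\Pi), \]
and $I(y):=\emptyset$ for $y\notin\Pi$. The module $\cL_{\beta^+}$ is cut out of $\cL_\beta$ by one condition at each $y$ with $\beta\in I(y)$. By Lemma \ref{lem:rank} (2), the difference $\dim_\mu\cL_\beta-\dim_\mu\cL_{\beta^+}$ is at most the probability that $\beta\in I(x)$. Since $\cL_0=\cL$ and $\bigcap_\beta\cL_\beta=0$, we get
\begin{equation}\label{eq:count}
\dim_\mu\cL\leq\E\,|I(x)|.
\end{equation}

\textit{Step 2: a bounded potential.}
Fix a finite set $I_0\subset\mathbb{Z}_{\geq0}^m$. For $t>0$ set
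\[ u_t:=\frac12\log\Bigl(1+\sum_{\beta\in I_0}e^{2t\,w\cdot\beta}B_{\cL_\beta}\Bigr). \]
The constant $1$ is the sum of the squared norms of the $N+1$ coordinate sections of $f^*\cO(1)$. Hence $f^*\omega+dd^cu_t\geq0$.

On $U$ consider the plurisubharmonic function
\[ \rho_t:=\frac12\sum_{i=1}^m\log(1+e^{2tw_i}|z_i|^2),\qquad0\leq\rho_t\leq c_t:=2mt+m . \]
The function equal to $\max(\psi+c_t,\rho_t)$ on $U$ and to $\psi+c_t$ on $K\setminus U$ is continuous and $\varepsilon\omega_V$-plurisubharmonic, because $\psi>0$ on $\partial U$. It equals $c_t$ near $\partial K$. Transport it to each $\gamma K$ with $\gamma x\in\Pi$, extend it by the constant $c_t$, and call the result $\chi_t$.

Set $\theta:=f^*\omega+\varepsilon\omega_V$, $\varphi_t:=u_t+\chi_t$ and $\theta_t:=\theta+dd^c\varphi_t\geq0$. For fixed $t$ the function $\varphi_t$ is equivariant, continuous, and bounded by a non-random constant. We have
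\[ \theta_t^m-\theta^m=dd^c\Bigl(\varphi_t\sum_{i=0}^{m-1}\theta_t^i\wedge\theta^{m-1-i}\Bigr). \]
The current in the parentheses has uniformly bounded mass on $D$, by the Chern--Levine--Nirenberg inequality. The translates of $U$ are disjoint, so Lemma \ref{lem:Stokes} gives
\begin{equation}\label{eq:mass}
\E\int_U\theta_t^m\leq\E\int_D\theta_t^m=\E\int_D\theta^m .
\end{equation}

\textit{Step 3: concentration of the mass.}
Suppose $x\in\Pi$. On $U$ use the coordinates $\zeta_i=e^{tw_i}z_i$. Let $t\to\infty$ with $\zeta$ in a bounded subset of $\C^m$. Then $|z|=O(e^{-t})$, so $\psi+c_t\leq-t+O(1)$. Hence for large $t$ we have
\[ \chi_t=\rho_t=\frac12\sum_i\log(1+|\zeta_i|^2). \]

Take a local holomorphic frame of $f^*\cO(1)$ of norm one at $x$. In this frame an orthonormal basis of $\cL_\beta$ defines a holomorphic map into $\ell^2$ near $x$. Its Taylor series contains only monomials of weight at least $w\cdot\beta$, and $z^\beta$ is the only monomial of exactly this weight. Therefore
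\[ e^{2t\,w\cdot\beta}B_{\cL_\beta}\longrightarrow\|\lambda_{x,\beta}\|^2\,|\zeta^\beta|^2 \]
locally uniformly in $\zeta$, where the norm is taken on $\cL_\beta$. A local potential of $\theta$ vanishing at $x$ tends to zero in these coordinates. So a local potential of $\theta_t$ converges locally uniformly on $\C^m$ to $\frac12\log P$, where
\[ P(\zeta)=\Bigl(1+\sum_{\beta\in I_0\cap I(x)}\|\lambda_{x,\beta}\|^2|\zeta^\beta|^2\Bigr)\prod_{i=1}^m(1+|\zeta_i|^2). \]
The convex hull of the exponents of $P$ contains the cubes $\beta+[0,1]^m$ for $\beta\in I_0\cap I(x)$. Their interiors are disjoint. By \eqref{eq:toric},
\[ \liminf_{t\to\infty}\int_U\theta_t^m\geq m!\,|I_0\cap I(x)|. \]
This also holds, trivially, when $x\notin\Pi$.

Apply Fatou's lemma and \eqref{eq:mass}, let $I_0$ increase to $\mathbb{Z}_{\geq0}^m$, and use \eqref{eq:count}. We obtain
\[ \dim_\mu\cL\leq\E\int_D\frac{(f^*\omega+\varepsilon\omega_V)^m}{m!}. \]
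Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\section{Holomorphic 1-forms and the upper bounds}

\subsection{Vanishing of $L^2$ 1-forms}
The obstruction to lifting a deformation of $f:V\to\C P^N$ to homogeneous coordinates is a $(0,1)$-form on $V$. The next lemma removes it when $m\geq2$. The proof is a variant of the cup product argument of Gromov \cite{GromovKahler} and Napier--Ramachandran \cite{NR}.

We use the following theorem of Cheeger--Gromov \cite{CG}, transferred from cochains to forms by Dodziuk \cite{Dodziuk}: \textit{on an amenable Galois covering of a closed Riemannian manifold, a non-zero $L^2$ harmonic form is not exact.}

\begin{lemma}\label{lem:forms}
If $m\geq2$, then every $L^2$ harmonic 1-form on $V$ is zero.
\end{lemma}

\begin{proof}
Suppose $h\neq0$ is a real $L^2$ harmonic 1-form. Then $*h$ is closed and not exact. By Poincar\'e duality there is a compactly supported closed real 1-form $a$ with $\int a\wedge*h\neq0$. So the harmonic projection of $a$ is not zero. Since $V$ is complete K\"ahler, this projection is $\alpha+\bar\alpha$ for a closed $L^2$ holomorphic 1-form $\alpha$. It differs from $a$ by an $L^2$ limit of differentials of compactly supported functions.

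Take $\gamma\in\Gamma$ outside a large finite set, and put $a':=\gamma^*a$ and $\alpha':=\gamma^*\alpha$. Then $a$ and $a'$ have disjoint supports. Also $|\langle\alpha,\alpha'\rangle|<\|\alpha\|^2$, so $\alpha$ and $\alpha'$ are linearly independent. The form $\Theta:=\overline{\alpha\wedge\alpha'}\wedge\omega_V^{m-2}$ is closed and bounded. Hence
\[ 0=\int_Va\wedge a'\wedge\Theta=\int_V(\alpha+\bar\alpha)\wedge(\alpha'+\bar\alpha')\wedge\Theta=\int_V\alpha\wedge\alpha'\wedge\Theta . \]
Thus $\alpha\wedge\alpha'=0$, and $\alpha'=g\alpha$ for a non-constant meromorphic function $g$.

Let $V'$ be the complement of a proper analytic set, chosen so that on $V'$ the function $g$ is holomorphic and $dg$ and $\alpha$ have no zeros. Both $\alpha$ and $\alpha'$ are closed. So on $V'$ we have $\alpha=u\,dg$, where $u$ has no zeros and $du\wedge dg=0$. If an irreducible component of the zero divisor of $g-t$ meets $V'$, then it does so in a connected dense open subset, and $u$ is a non-zero constant there. By Fubini's theorem,
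\[ \int_{\C}\Bigl(\int_{V'\cap\{g=t\}}|u|^2\omega_V^{m-1}\Bigr)\sqrt{-1}\,dt\wedge d\bar t=\int_V\sqrt{-1}\,\alpha\wedge\bar\alpha\wedge\omega_V^{m-1}<\infty . \]
So for almost every $t$ all these components have finite volume. By Lelong's inequality, a hypersurface has volume bounded below in each unit ball centered on it. Hence the components are compact. Thus almost every point of $V$ lies on a compact hypersurface. This contradicts (V), since $m\geq2$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:smooth}}
We apply Section 3 with $Y=\C P^N$, and fix an invariant measure $\mu$. Let $F$ be the section of $f^*\cO(1)^{N+1}$ given by the homogeneous coordinates, so that $|F|=1$. The Euler sequence reads
\[ 0\to\cO_V\xrightarrow{\ F\ }f^*\cO(1)^{N+1}\to f^*T\C P^N\to0 . \]
For $v\in\cT$ let $\hat v$ be its smooth lift orthogonal to $F$.

Let $p\geq1$, and let $\ell=(\ell_1,\dots,\ell_p)$ be independent standard complex Gaussian linear forms on $\C^{N+1}$. By Fubini's theorem, almost every $\ell$ satisfies
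\begin{equation}\label{eq:log}
\E\int_D\bigl|\log|\ell_i(F)|\bigr|<\infty\qquad(1\leq i\leq p).
\end{equation}
Let $\cK_\ell$ be the set of $v\in\cT$ having a holomorphic lift $G$, not necessarily $L^2$, with $\ell_1(G)=\dots=\ell_p(G)=0$. Such a lift must be
\begin{equation}\label{eq:lift}
G=\hat v-\frac{\ell_1(\hat v)}{\ell_1(F)}F .
\end{equation}
Divisibility by $\ell_1(F)$ is a closed condition on holomorphic sections, so $\cK_\ell$ is a module.

\begin{proposition}\label{prop:lift}
Suppose $\cK_\ell=0$ for almost every $\ell$. Then $\dim_\mu\cT\leq p\,e(\mu)$. If $m\geq2$, then moreover $\dim_\mu\cT\leq p\dim_\mu\cL$.
\end{proposition}

\begin{proof}
First let $m\geq2$. We have $\bar\partial\hat v=\alpha_vF$, where $\alpha_v$ is a $\bar\partial$-closed $(0,1)$-form. It is obtained by applying the second fundamental form of the Euler sequence to $v$ and $\overline{df}$. Hence $|\alpha_v|\leq C|v|$.

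Let $\Box$ be the $\bar\partial$-Laplacian on $L^2$ $(0,1)$-forms, and $P_\delta$ its spectral projection for $[0,\delta]$. The range of $P_\delta$ has finite von Neumann dimension by elliptic regularity \cite{Atiyah}. This dimension tends to zero as $\delta\to0$, because $\ker\Box=0$ by Lemma \ref{lem:forms}. By Lemma \ref{lem:rank}, the module $\cT_\delta:=\{v\in\cT\mid P_\delta\alpha_v=0\}$ satisfies $\dim_\mu\cT_\delta\to\dim_\mu\cT$.

For $v\in\cT_\delta$ the function $u:=\bar\partial^*\Box^{-1}\alpha_v$ satisfies $\bar\partial u=\alpha_v$ and $\|u\|\leq\delta^{-1/2}\|\alpha_v\|$. So $\hat v-uF$ is an $L^2$ holomorphic lift of $v$. The equivariant bounded operator
\[ \cT_\delta\to\cL^{\oplus p},\qquad v\mapsto\ell(\hat v-uF), \]
has kernel contained in $\cK_\ell=0$. Thus $\dim_\mu\cT\leq p\dim_\mu\cL$. By Theorem \ref{thm:CS} this is at most $p\,e(\mu)$.

Now let $m=1$. By Bertini's and Fubini's theorems, for almost every $\ell$ the zeros of each $\ell_i(F)$ are almost surely simple. Let $\cT'$ consist of those $v\in\cT$ for which $\ell_i(\hat v)$ vanishes at the zeros of $\ell_i(F)$, for all $i$. By Lemma \ref{lem:rank} (2),
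\begin{equation}\label{eq:Crofton}
\dim_\mu\cT\leq\dim_\mu\cT'+\sum_{i=1}^p\E\,|\{\ell_i(F)=0\}\cap D| .
\end{equation}
The section \eqref{eq:lift} and the functions $\ell_i(\hat v)/\ell_i(F)-\ell_1(\hat v)/\ell_1(F)$ do not change if we replace $\hat v$ by a local holomorphic lift. So they are holomorphic for $v\in\cT'$. The functions vanish by \eqref{eq:log} and Lemma \ref{lem:Liouville}. This means $\cT'\subset\cK_\ell=0$. By Crofton's formula, the average over $\ell$ of the sum in \eqref{eq:Crofton} is $p\,e(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $p=n+1$. Fix $f$ and a point $z$ such that $f(z)$ is a smooth point of $X_f$. Near $z$, lifts of tangent sections lie in a subbundle of $f^*\cO(1)^{N+1}$ of rank at most $n+1$. Almost every $\ell$ is injective on this subbundle at $z$, and hence near $z$. A holomorphic lift killed by $\ell$ then vanishes near $z$, and hence everywhere.

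By Fubini's theorem $\cK_\ell=0$ for almost every $\ell$. Proposition \ref{prop:lift} gives $\dim_\mu\cT\leq(n+1)e(\mu)\leq(n+1)e(\M)$ for every $\mu$. Now apply Theorem \ref{thm:linear}.
\end{proof}

For $X=\C P^N$ and $m\geq2$, the last statement of Proposition \ref{prop:lift} gives in the same way
\begin{equation}\label{eq:upper}
\dim(\M:\Gamma)\leq2(N+1)\,h^0(\M).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
It suffices to show that $\cK_\ell=0$ for $p=n$ and almost every $\ell$.

We recall why $K_X(n)$ has no base points. Through each point of $X$ there is a smooth connected linear curve section $C$. The restriction of $K_X(n)$ to $C$ is $K_C(1)$, which has no base points because $\deg C\geq2$. Its sections extend to $X$ by the Kodaira vanishing theorem, applied to the successive hyperplane sections.

Let $E\subset\cO(1)^{N+1}|_X$ be the inverse image of $TX$. It has rank $n+1$ and determinant $K_X^{-1}$. So $\kappa:=\ell_1\wedge\dots\wedge\ell_n$ is a section of $\Lambda^nE^*\otimes\cO(n)=E\otimes K_X(n)$. Where $\kappa\neq0$, it spans the kernel of $\ell$ on $E$. At each point of $X$ it is distributed as the wedge product of $n$ independent standard Gaussian vectors in $\C^{n+1}$. By Gram--Schmidt, $|\kappa|^2$ is a product of independent Gamma variables of shapes $2,\dots,n+1$. Hence $|\kappa|^{-2}$ has finite mean, independent of the point. Thus almost every $\ell$ satisfies
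\begin{equation}\label{eq:kappa}
\E\int_D|\kappa\circ f|^{-2}<\infty .
\end{equation}

Let $v\in\cK_\ell$ have the lift $G$, and let $\sigma\in H^0(X,K_X(n))$. Outside the zeros of $\kappa\circ f$ we have $G\otimes(\sigma\circ f)=u\cdot(\kappa\circ f)$ with a holomorphic function $u$. By \eqref{eq:kappa} this function is locally $L^2$ on $V$, so it extends holomorphically to $V$. By \eqref{eq:lift},
\[ |u|\leq\frac{C\,|v|}{|\ell_1(F)|\,|\kappa\circ f|}. \]
By \eqref{eq:log}, \eqref{eq:kappa} and Lemma \ref{lem:Liouville} we get $u=0$. Letting $\sigma$ run through a basis gives $G=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Hermitian}}
We apply Section 3 with $Y=X$, and put $n=\dim_\C X$. Define the bounded function $J\geq0$ by $(f^*\omega)^m/m!=J\,d\vol$.

The operator $v\mapsto\sqrt J\,v$ is injective on $\cT$. This is clear if $J\not\equiv0$. If $J\equiv0$, then by (V) almost every point of $V$ lies on a non-compact irreducible component of a fiber of $f$. On such a component, $v$ is a holomorphic map into a fixed vector space which tends to zero at infinity. So $v=0$ by the maximum principle.

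Next we claim that, with a constant $C$ depending only on $X$,
\begin{equation}\label{eq:mean}
|v(y)|^2\leq C\int_V|v|^2J\qquad\text{if }v\in\cT\text{ and }J(y)>0 .
\end{equation}
Here $m\leq n$. Take a chart $\phi$ from a neighborhood of $f(y)$ onto the unit ball of $\C^n$, with $\phi(f(y))=0$ and with metric distortion bounded in terms of $X$. Let $\delta>0$. On the domain of $\phi\circ f$ the function $u:=\max(|d\phi(v)|^2-\delta,0)$ is plurisubharmonic. The map $\phi\circ f$ is proper on the support of $u$, since $v$ tends to zero at infinity. So $T:=(\phi\circ f)_*u$ is a positive current of bidimension $(m,m)$ on the ball, and $dd^cT\geq0$.

For such a current, the mass in the ball of radius $r$ divided by $\pi^mr^{2m}/m!$ is non-decreasing in $r$ (Skoda \cite{Skoda}). Its limit as $r\to0$ is at least $u(y)$, because $f$ is an immersion at $y$. Letting $r\to1$ and $\delta\to0$ proves \eqref{eq:mean}.

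The closure of $\sqrt J\,\cT$ in $L^2$ has an orthonormal basis of the form $\{\sqrt J\,v_j\}$. By \eqref{eq:mean} we have $\sum_jJ|v_j|^2\leq nCJ$. Lemma \ref{lem:rank} gives $\dim_\mu\cT\leq nC\,e(\mu)$, and Theorem \ref{thm:linear} finishes the proof. \qed

\section{Constructing deformations in $\C P^N$}

Let $\M$ be an invariant family of maps $V\to\C P^N$, and let $0<\delta\leq1/2$. With $F$ as in Subsection 5.2, set
\[ \M^\delta:=\{[F+G]\mid f\in\M,\ G\in H^0(V,f^*\cO(1))^{N+1},\ \textstyle\sup_V|G|\leq\delta\}. \]
This is an invariant family by Montel's theorem. For $g=[F+G]$ we have $g^*\omega=f^*\omega+dd^c\log|F+G|$. The function $\log|F+G|$ is $O(\delta)$ in $C^2$, uniformly on $V$. Hence
\begin{equation}\label{eq:nbhd}
e(\M^\delta)=e(\M),\qquad(\M_c)^\delta\subset\M_{c'}\quad\text{if $c<c'$ and $\delta$ is small}.
\end{equation}
The first statement follows from Stokes' theorem, with cut-off functions adapted to the F{\o}lner sets.

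\begin{proposition}\label{prop:lower}
$\dim(\M^\delta:\Gamma)\geq2(N+1)\,h^0(\M)$.
\end{proposition}

We have to pass from $L^2$ sections to uniformly small ones without losing dimension. For linear and algebraic systems, comparisons between mean dimension and von Neumann dimension were studied by Gromov \cite{Gromov} and Li--Liang \cite{LL}. We use the following elementary device.

\begin{lemma}\label{lem:threshold}
Let $W$ be a finite dimensional Euclidean space. Let $\lambda_1,\lambda_2,\dots$ be linear functionals on $W$ with trivial common kernel and $\sum_i\lambda_i(G)^2\leq\|G\|^2$. For $s>0$ let $\pi$ be the nearest point projection onto $\{G\mid\sup_i|\lambda_i(G)|\leq s\}$. Then, for every $k>0$, the map $G\mapsto G-\pi(G)$ sends the closed ball of radius $s\sqrt k$ into a finite union of linear subspaces of dimension at most $k$.
\end{lemma}

\begin{proof}
The convex set is bounded, and $\sum_i\|\lambda_i\|^2\leq\dim W$. So only finitely many of the constraints matter, and the set is a polytope. The vector $G-\pi(G)$ lies in the span of the gradients of those $\lambda_i$ with $|\lambda_i(\pi(G))|=s$. There are at most $k$ of them, since $\|\pi(G)\|\leq\|G\|\leq s\sqrt k$.
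\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix an invariant measure $\mu$ on $\M$. The operator $\Lambda:G\mapsto F\wedge G$ is injective on $\cL^{\oplus(N+1)}$, because $V$ has no non-zero $L^2$ holomorphic function. For $0<\eta<1$ let $\cH_\eta$ be the spectral subspace of $\Lambda^*\Lambda$ for $[\eta^2,\infty)$. Then $d_\eta:=\dim_\mu\cH_\eta$ tends to $(N+1)\dim_\mu\cL$ as $\eta\to0$.

Fix $\eta$, and let $P$ be the projection onto $\cH_\eta$. Let $Q$ run through the F{\o}lner sequence, and set $\Omega:=QD$ and $T:=P1_\Omega P$. Then $\E\tr T=d_\eta|Q|$ and
\[ \E\tr(T-T^2)=\E\|1_{V\setminus\Omega}P1_\Omega\|_{HS}^2=\sum_\gamma|Q\gamma\setminus Q|\;\E\|1_{\gamma D}P1_D\|_{HS}^2=o(|Q|). \]
The last step is dominated convergence. The number of eigenvalues of $T$ in $[1-\eta^2/4,1]$ is at least $\tr T-4\eta^{-2}\tr(T-T^2)$. So we can choose $f\in\M$, depending on $Q$, for which the corresponding eigenvectors span a space $W\subset\cH_\eta$ with $\dim_\C W\geq(d_\eta-o(1))|Q|$. For $G\in W$ we have
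\begin{equation}\label{eq:below}
\|F\wedge G\|_{L^2(\Omega)}\geq\eta\|G\|-\|G\|_{L^2(V\setminus\Omega)}\geq\frac\eta2\|G\| .
\end{equation}

Cover $V$ by the translates of finitely many coordinate polydiscs of radius $1/2$. Choose them so small in $V$ that, for every map in $\M$, the pull-back of $\cO(1)$ has a holomorphic frame of norm between $1/2$ and $2$ on each concentric polydisc of radius $2$. Let the $\lambda_i(G)$ be the real and imaginary parts of all Taylor coefficients of the components of $G$ at the centers, multiplied by a small constant. Then
\[ \sum_i\lambda_i(G)^2\leq\|G\|^2,\qquad\sup_V|G|\leq C_0\sup_i|\lambda_i(G)|, \]
with $C_0$ independent of $f$ and $Q$. Choose $s>0$ with $C_0s\leq\min(\delta,\eta/4)$, and apply Lemma \ref{lem:threshold} with $k=\eta|Q|$. On the ball of radius $s\sqrt k$ in $W$ we get a continuous map
\[ G\longmapsto\bigl([F+\pi(G)],\ G-\pi(G)\bigr)\in\M^\delta\times\Sigma, \]
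where $\Sigma$ is a finite polyhedron of dimension at most $k$.

We use the distance $|a\wedge b|/(|a||b|)$ on $\C P^N$. Suppose that the images of $G$ and $G'$ have equal second components, and first components at $d_Q$-distance at most $\varepsilon$. Then $\Delta:=G-G'=\pi(G)-\pi(G')$, and on $\Omega$ we have
\[ |F\wedge\Delta|\leq|(F+\pi(G))\wedge(F+\pi(G'))|+|\pi(G)||\Delta|\leq4\varepsilon+\frac\eta4|\Delta| . \]
By \eqref{eq:below}, $\|\Delta\|\leq16\varepsilon\eta^{-1}\sqrt{|Q|\vol(D)}$. This is less than $s\sqrt k$ if $\varepsilon$ is small, independently of $Q$.

Now compose the first component with an optimal $\varepsilon$-embedding of $(\M^\delta,d_Q)$. The value of $\Widim$ for Euclidean balls gives
\[ \Widim_\varepsilon(\M^\delta,d_Q)+\eta|Q|\geq2\dim_\C W\geq(2d_\eta-o(1))|Q| . \]
Hence $\dim(\M^\delta:\Gamma)\geq2d_\eta-\eta$. Let $\eta\to0$ and take the supremum over $\mu$.
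\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The two inequalities follow from \eqref{eq:upper}, \eqref{eq:nbhd} and Proposition \ref{prop:lower}. They give equality wherever the monotone function $c\mapsto\dim(\M_c:\Gamma)$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
The upper bound is Theorem \ref{thm:main}. For the lower bound let $k$ be large. Since $N\geq m$, we can choose $N+1$ sections of $A^k$ over $V/\Gamma$ without common zeros. They define a $\Gamma$-invariant map $f:V\to\C P^N$ with $f^*\cO(1)\cong A^k$. Let $\M:=\{f\}$. By \eqref{eq:nbhd},
\[ e(\M^\delta)=e(\M)=\frac{k^m}{m!}\int_{V/\Gamma}\omega_V^m . \]
For large $k$ the Bochner--Kodaira inequality shows that there are no non-zero $L^2$ harmonic $(0,i)$-forms with values in $A^k$ for $i>0$. Atiyah's $L^2$ index theorem \cite{Atiyah} then says that $h^0(\M)=\chi(V/\Gamma,A^k)$. By Riemann--Roch this is $e(\M)+O(k^{m-1})$. Proposition \ref{prop:lower} gives
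\[ \frac{\dim(\M^\delta:\Gamma)}{e(\M^\delta)}\geq2(N+1)-O(1/k).\qedhere \]
\end{proof}

\end{document}
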